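\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\kk}{\Bbbk}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Nu}{\mathcal{N}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\eps}{\varepsilon}

\title{Isometric Immersions of Spheres in Low Codimension:\\ With a Proof of Moore's Extension Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Moore's conjecture that every smooth isometric immersion of the round sphere $S^n$ into $\R^N$, with $N\le 2n-1$, extends to a smooth isometric immersion of the closed flat ball of dimension $n+1$. No assumption is made on the rank of the second fundamental form. We show that the immersion does not lengthen chords, construct a smooth family of formal extensions along the sphere, and use these to prove that the unique $1$-Lipschitz extension is smooth up to the boundary. As an application, every such immersion is isometrically homotopic to a standard embedding.
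\end{abstract}

\section{Introduction}

It is proved in \cite{Moo96} that a smooth isometric immersion of the unit sphere $S^n$ into $\R^N$, where $N\le\min(n+2,2n-1)$, is the restriction of a smooth isometric immersion of the flat ball bounded by $S^n$. Moore conjectures that the same is true whenever $N\le 2n-1$; the conjecture is stated as open in \cite[Section~2]{Moo25}. It says that in this range the only way to bend the sphere is to bend the ball inside it.

A proof has to deal with three difficulties:
\begin{enumerate}
\item When $N=2n-1$ there are local isometric immersions of the sphere which do not come from flat ones \cite{Moo77}. These must be excluded by a global argument.
\item Where the second fundamental form has constant rank, an extension is obtained by filling in the spherical leaves of a foliation with flat discs. In large codimension, the discs spanned by disjoint spheres could a priori cross each other.
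\item The rank can jump on a complicated closed set, and near this set the leaves need not vary continuously. Smoothness has to be proved there, both on the sphere and inside it.
\end{enumerate}

In this article we overcome these difficulties and prove the conjecture in all dimensions. The precise statement and an overview of the proof are given in Section~\ref{sec:summary}.

Several parts of the problem have been studied before. The pointwise structure of the second fundamental form was determined by O'Neill \cite{One65} and by Moore \cite{Moo77}, who introduced flat bilinear forms with values in a Lorentzian space for this purpose. Local extensions away from the singular set are classical, see \cite{DT92}. Extensions and isometric homotopies in codimension two were investigated by Henke \cite{Hen76} and Whitt \cite{Whi79}. To our knowledge, the codimension two theorem of \cite{Moo96} is the strongest global result in the literature.

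Our approach does not require a description of the singular set. A two-point maximum principle, of the kind familiar from \cite{Hui98}, and Kirszbraun's theorem produce the candidate extension at the outset. Smoothness along the sphere is then reduced to an algebraic statement on the absence of poles. This step is related to Joris's theorem that a function with smooth square and cube is smooth \cite{Jor82}. The holomorphic approximation used for that theorem in \cite{Thi20} is replaced here by approximation over a non-archimedean field.

\section{Preliminaries and Summary}

\subsection{Notations and Conventions}

Smooth means $C^\infty$. Throughout, $n\ge2$, $m:=n+1$ and $N\le 2n-1$. We denote the closed unit ball of $\R^m$ by $B$, its interior by $B^\circ$, its boundary by $S$, and the standard basis by $e_1,\dots,e_m$. We fix a smooth isometric immersion $f:S\to\R^N$ with second fundamental form $\alpha$. The derivative in the direction of a vector $U$ is $\partial_U$, and $\conv$ is the convex hull.

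We write $O(s^\infty)$ for a quantity which is $O(|s|^k)$ for every $k$. A \emph{representative} of a real formal power series is a smooth map having it as Taylor series; one exists by Borel's lemma. An integral domain is \emph{formally real} if a sum of squares vanishes only when each term does. Power series rings and fraction fields of such domains are again formally real.

Suppose $\Theta$ is a formal substitution in $m$ variables whose Jacobian matrix has rank $m$ over the fraction field. Then $\varphi\circ\Theta=0$ implies $\varphi=0$, because by the chain rule all derivatives of $\varphi$ satisfy the same equation. We call such a substitution \emph{dominant}. The analytic results that we quote are stated in Appendix~\ref{app}.

\subsection{Flat bilinear forms}

Let $V$ and $W$ be finite dimensional vector spaces over a formally real field, and let $W$ carry a non-degenerate symmetric bilinear form. A symmetric bilinear map $\beta:V\times V\to W$ is \emph{flat} if
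\[
Q(X,Y,Z,U):=\ip{\beta(X,Y),\beta(Z,U)}
\]
is totally symmetric. We put $\beta_X:=\beta(X,\cdot)$ and $\ker\beta:=\{X:\beta_X=0\}$.

\begin{lemma}[Moore \cite{Moo77}]\label{lem:moore}
Suppose $\beta$ is flat, $\beta_X$ has maximal rank and $Y\in\ker\beta_X$. Then $\beta_Y(V)\subseteq\beta_X(V)\cap\beta_X(V)^\perp$.
\end{lemma}
\begin{proof}
We have $\ip{\beta(Y,Z),\beta(X,U)}=\ip{\beta(Y,X),\beta(Z,U)}=0$. Also $\beta_{X+tZ}(Y)=t\beta(Y,Z)$. If this vector were not in $\beta_X(V)$, then $\beta_{X+tZ}$ would have larger rank than $\beta_X$ for all but finitely many $t$.
\end{proof}

When $W$ is a subspace of a coordinate space with the sum of squares form, the lemma gives the Chern--Kuiper inequality $\dim\ker\beta\ge\dim V-\dim W$. In this case the identity
\begin{equation}\label{eq:gauss}
|\beta(X,Y)|^2=\ip{\beta(X,X),\beta(Y,Y)}
\end{equation}
shows that $\beta(X,X)=0$ implies $X\in\ker\beta$.

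\subsection{Formal isometries}\label{sec:formal}

Consider a formally real domain with $m$ commuting derivations, regarded as Cartesian partial derivatives. A \emph{formal isometry} is an $N$-tuple $T$ of its elements whose Jacobian matrix $J=dT$ satisfies $J^tJ=I$. Differentiating this equation shows that the Hessian $\gamma:=D^2T$ is orthogonal to the image of $J$ and is flat. Its kernel $\D$ therefore has rank at least $2m-N\ge3$.

A \emph{normal basis} of $\D$ is a basis of the form
\[
W_a=e_a+\sum_{\mu\notin I}w_a^\mu e_\mu,\qquad a\in I\subseteq\{1,\dots,m\}.
\]
Given one, we let $E:=\operatorname{span}\{e_\mu:\mu\notin I\}$ and $C_aY:=\partial_YW_a\in E$.

\begin{lemma}[Splitting tensors]\label{lem:split}
For $a,b\in I$ and all vectors $Y,U$,
\begin{gather}
\partial_{W_a}J=0,\qquad \partial_{W_a}W_b=0,\label{eq:geod}\\
\gamma(C_aY,U)=\gamma(Y,C_aU),\label{eq:sym}\\
C_aC_b=C_bC_a.\label{eq:comm}
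\end{gather}
\end{lemma}
\begin{proof}
The first equation is the definition of $\D$. Differentiating it gives $\gamma(C_aY,U)=-D^3T(W_a,Y,U)$, which proves \eqref{eq:sym}. Taking $Y=W_b$ shows that $C_aW_b\in\D\cap E=0$.

The last assertion is the commutativity of the centre of a quartic form, cf.\ \cite{Har75}. By \eqref{eq:sym} and the symmetry of $Q$, each $C_a$ can be moved between any two slots of $Q$. Hence
\[
Q(C_aC_bY,U,Z,Z')=Q(Y,C_aU,C_bZ,Z')=Q(C_bC_aY,U,Z,Z').
\]
Thus $Y':=[C_a,C_b]Y$ satisfies $|\gamma(Y',U)|^2=0$ for all $U$, and $Y'\in\D\cap E=0$.
\end{proof}

Now suppose $T$ is a real formal power series centred at $z\in\R^m$. Let $\Delta_k(T)$ be the sum of the squares of the $k\times k$ minors of the map $Y\mapsto\gamma_Y$, with $\Delta_0=1$. The \emph{rank} of $T$ is the rank of this map at $z$. The \emph{generic rank} $r=r(T)\le m-3$ is the largest $k$ for which the series $\Delta_k(T)$ is non-zero. We say $T$ is \emph{regular} if these two ranks agree.

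\begin{lemma}[Straight leaves]\label{lem:straight}
Let $\Lambda$ be a ring of formal power series in one or more variables $s$, with coefficients in $\R$ or in a real polynomial ring. Suppose $c,v\in\Lambda^m$ satisfy $c|_{s=0}=z$, $\Delta_r(T)(c)\ne0$ and $v\in\ker\gamma(c)$. Then in $\Lambda[[t]]$,
\[
J(c+tv)=J(c),\qquad T(c+tv)=T(c)+tJ(c)v .
\]
\end{lemma}
\begin{proof}
Over the fraction field of $\Lambda$, the series $w\mapsto T(c+w)$ is a regular formal isometry, so its kernel has a normal basis. The field $W=\sum v_aW_a$ equals $v$ at $w=0$, and $\partial_WW=0$ and $\partial_WJ=0$ by \eqref{eq:geod}. Its integral curve is therefore $w=tv$, and $J$ is constant along it.
\end{proof}

Let $c(s)$ be a formal arc through $z$ with $\Delta_r(T)(c)\neq0$. Among the $r\times r$ minors of $\gamma(c(s))$, choose one of least order in $s$. Cramer's rule then gives a normal basis $W_a(s)\in\R[[s]]^m$ of $\ker\gamma(c(s))$. We call $P_c:=\operatorname{span}\{W_a(0)\}$ the \emph{limit plane} along $c$. It has dimension $m-r\ge3$, and by Lemma~\ref{lem:straight} the series $T$ is affine on $z+P_c$.

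A regular formal isometry can be continued along its \emph{leaf}, the affine plane $z+\ker\gamma(z)$. Choose orthonormal coordinates with $z=0$ in which $\ker\gamma(0)=\operatorname{span}\{e_a:a\in I\}$. For $p\in E$ put $\Psi(p,q):=p+\sum q_aW_a(p)$. By Lemma~\ref{lem:straight},
\begin{equation}\label{eq:cont}
T(\Psi(p,q))=T(p)+\sum q_aJ(p)W_a(p).
\end{equation}
Both $\Psi$ and the right hand side are formal in $p$ but affine in $q$, so they make sense for every real $q$. The Jacobian determinant of $\Psi$ at $p=0$ is
\[
\delta(q)=\det\Bigl(I+\sum q_aC_a(0)|_E\Bigr).
\]
Zeros of $\delta$ are called \emph{focal points}. At any other point $q$ of the leaf, \eqref{eq:cont} defines a formal series $T^q$, the \emph{continuation} of $T$ to $q$. It satisfies $dT^q\circ\Psi=J(p)$, so it is a regular formal isometry of the same rank. All the $T^q$ are described by the same formal family of planes and affine maps. Hence they are continuations of one another.

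\begin{lemma}[Rational continuation]\label{lem:rational}
The polynomial $\delta$ is a product of real affine functions. For each multi-index $\nu$, the function $q\mapsto\partial^\nu T^q(q)$ is a polynomial divided by $\delta^{2|\nu|}$, and the degree of this polynomial is bounded in terms of $m$ and $\nu$.
\end{lemma}
\begin{proof}
The second statement follows from \eqref{eq:cont} and the chain rule. For the first, suppose $C_a(0)Y=\lambda Y$ with $Y\in E\otimes\mathbb C$ and $\lambda\notin\R$. By \eqref{eq:sym}, $\gamma(Y,\bar Y)=0$. For real $U$ this gives $\ip{\gamma(Y,U),\gamma(\bar Y,U)}=\ip{\gamma(Y,\bar Y),\gamma(U,U)}=0$, hence $Y=0$. So the $C_a(0)|_E$ have real eigenvalues. Since they commute, they are simultaneously triangularizable over $\R$.
\end{proof}

\subsection{Summary of Results}\label{sec:summary}

\begin{theorem}[Extension of isometric immersions of spheres]\label{thm:main}
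Let $n\ge2$ and $N\le2n-1$, and let $f:S^n\to\R^N$ be a smooth isometric immersion. There is a unique $1$-Lipschitz map $F:B\to\R^N$ with $F|_{S^n}=f$. This map is smooth on the closed ball and is an isometric immersion.
\end{theorem}

The proof has four parts. In Section~\ref{sec:lip} we show that $f$ is $1$-Lipschitz for the chordal distance, which yields $F$. In Section~\ref{sec:bdry} we extend the Taylor series of $f$ at each $x\in S$ to a formal isometry $T_x$, and prove that $T_x$ depends smoothly on $x$. In Section~\ref{sec:transport} we continue these series along their leaves and obtain formal isometries with uniformly bounded coefficients at all points of $B^\circ$. Finally, in Section~\ref{sec:smooth} we show, by descending induction on the generic rank, that they are the Taylor series of $F$.

\section{The Lipschitz extension}\label{sec:lip}

In this section we construct $F$ and deduce a pointwise degeneracy of $\alpha$. We begin with a classical lemma of Otsuki.

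\begin{lemma}\label{lem:otsuki}
At each point of $S$ there is a unit tangent vector $X$ with $|\alpha(X,X)|\le1$.
\end{lemma}
\begin{proof}
Let $X$ minimize $|\alpha(X,X)|$ among unit vectors, and suppose the minimum exceeds $1$. The map $\alpha_X$ sends $X^\perp$ into the orthogonal complement of $\alpha(X,X)$ in the normal space, which has dimension at most $n-2$. So $\alpha(X,Y)=0$ for some unit $Y\perp X$. Minimality on the circle through $X$ and $Y$ gives $\ip{\alpha(X,X),\alpha(Y,Y)}\ge|\alpha(X,X)|^2>1$. By the Gauss equation the left hand side equals $1$, a contradiction.
\end{proof}

\begin{proposition}[Chords are not lengthened]\label{prop:short}
For all $x,y\in S$ we have $|f(x)-f(y)|\le|x-y|$.
\end{proposition}
\begin{proof}
Suppose $L:=\sup|f(x)-f(y)|^2/|x-y|^2>1$. The ratio tends to $1$ on the diagonal, so the supremum is attained at a pair $x\neq y$. Let $\cos\theta=\ip{x,y}$, and split $d:=f(x)-f(y)$ into its tangential and normal parts $d^\top,d^\perp$ at $x$. The function $|f(\cdot)-f(y)|^2-L|\cdot-y|^2$ has the maximum $0$ at $x$. Its value and its first two derivatives give
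\[
|d|^2=2L(1-\cos\theta),\qquad |d^\top|=L\sin\theta,\qquad -\ip{d^\perp,\alpha(X,X)}\ge 1-L\cos\theta
\]
for all unit tangent vectors $X$. From $|d^\top|\le|d|$ we get $L(1+\cos\theta)\le2$, so $1-L\cos\theta>0$. Moreover
\[
(1-L\cos\theta)^2-|d^\perp|^2=(L-1)^2>0.
\]
Hence $|\alpha(X,X)|>1$ for every unit $X$, contradicting Lemma~\ref{lem:otsuki}.
\end{proof}

By Kirszbraun's theorem, $f$ has a $1$-Lipschitz extension $F:B\to\R^N$. We fix one for the rest of the article. It is controlled by the following lemma, in which an \emph{affine isometry} is a distance preserving affine map $\R^m\to\R^N$.

\begin{lemma}[Rigidity on convex hulls]\label{lem:hull}
Let $A$ be an affine isometry, and suppose $x_i\in S$ satisfy $|f(x_i)-A(x_i)|\le\eta\le1$. Then $|F(w)-A(w)|^2\le5\eta$ for all $w\in\conv\{x_i\}$.
\end{lemma}
\begin{proof}
Write $w=\sum\lambda_ix_i$ as a convex combination. Then
\[
|F(w)-A(w)|^2+\sum\lambda_i|w-x_i|^2=\sum\lambda_i|F(w)-A(x_i)|^2\le\sum\lambda_i(|w-x_i|+\eta)^2.\qedhere
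\]
\end{proof}

Let $\beta(X,Y):=(\ip{X,Y},\alpha(X,Y))$. It takes values in the sum of $\R$ and the normal space, which we equip with the Lorentzian form $-t^2+|\cdot|^2$. By the Gauss equation $\beta$ is flat.

\begin{proposition}[Degeneracy]\label{prop:degen}
For every tangent vector $X$ of $S$, the map $\beta_X$ has non-zero kernel.
\end{proposition}
\begin{proof}
A unit speed curve of curvature $\kappa$ has squared chord length $s^2-\kappa^2s^4/12+O(s^5)$. Applying Proposition~\ref{prop:short} to great circles, we find $|\alpha(Z,Z)|\ge|Z|^2$. That is, $Q(Z,Z,Z,Z)\ge0$ for all $Z$.

Suppose $\beta_X$ is injective. Then $N=2n-1$ and $\beta_X$ is bijective. Define a commutative product with unit $X$ by $YZ:=\beta_X^{-1}\beta(Y,Z)$, and a Lorentzian form by $b(Y,Z):=\ip{\beta_XY,\beta_XZ}$. The expressions $b(YZ,U)=Q(X,Y,Z,U)$ and $b(YZ,UV)=Q(Y,Z,U,V)$ are totally symmetric, so the product is associative.

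Choose $Y$ with $b(Y,Y)<0$. After adding a small multiple of $X$, we can assume that the spectrum of $Y$ avoids the imaginary axis. Then $Y^2$ has a principal fourth root $Z$ in this real algebra, and $Q(Z,Z,Z,Z)=b(Z^4,X)=b(Y,Y)<0$. This is a contradiction.
\end{proof}

\section{Formal extensions along the sphere}\label{sec:bdry}

\subsection{Existence of formal extensions}

On a hemisphere we use the coordinates $y=(z_1,\dots,z_n)$, $|y|<1$, and $h=1-|z|^2$. In this section $\partial_1,\dots,\partial_n,\partial_h$ denote their coordinate vector fields, and $x=x(y)$ is the position vector of $S$. Thus
\[
\partial_U=\sum_{i\le n}U_i\partial_i+dh(U)\,\partial_h,\qquad dh(U)=-2\ip{z,U}.
\]

\begin{definition}
A \emph{model} is a formally real unique factorization domain $R\supseteq\R$ with $n$ commuting derivations $\partial_i$, together with an $\R$-algebra homomorphism $\iota$ from the smooth functions of $y$ to $R$ that commutes with the $\partial_i$. An \emph{extension} in the model is a formal isometry $T\in R[[h]]^N$ with constant term $\iota f$.
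\end{definition}

The basic example is the \emph{Taylor model} $R=\R[[y-y_0]]$, in which $\iota$ takes the Taylor series at $y_0$. We will often suppress $\iota$.

\begin{proposition}[Existence of extensions]\label{prop:exist}
Every model admits an extension.
\end{proposition}
\begin{proof}
We first construct an extension over the fraction field $\K$ of $R$, and then show that it has no poles.

\emph{Step 1: The umbilical normal.} Proposition~\ref{prop:degen} says that certain minors vanish identically, so it remains true over $\K$. An isotropic subspace of the Lorentzian space has dimension at most one, because $\K$ is formally real. Hence Lemma~\ref{lem:moore} provides a tangent vector $Y\ne0$ and a unit normal $\xi$ with $\beta(Y,Z)=\ip{Y,Z}(1,\xi)$ for all $Z$. By flatness, $\beta(Z,U)$ is orthogonal to $\beta(Y,Y)$, that is, $\ip{\alpha(Z,U),\xi}=\ip{Z,U}$.

It follows that $\gamma_0:=\alpha-\ip{\cdot,\cdot}\xi$ is flat and takes values in the normal vectors orthogonal to $\xi$. These form a space of dimension at most $n-2$. So $\Nu:=\ker\gamma_0$ has dimension at least $2$. Define a matrix $J_0$ by $J_0Y=\partial_Yf$ for tangent $Y$ and $J_0x=-\xi$. Then $J_0^tJ_0=I$, and $(\partial_YJ_0)Z=\gamma_0(Y,Z)$ for tangent $Y,Z$.

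\emph{Step 2: The ruled extension.} Let $0\ne X\in\Nu$ and let $Y$ be tangent. Differentiate $(\partial_YJ_0)X=0$ along $X$ and $(\partial_XJ_0)X=0$ along $Y$, and subtract. Since $(\partial_{[X,Y]}J_0)X=0$, we obtain
\begin{equation}\label{eq:codazzi}
(\partial_YJ_0)\,\partial_XX=(\partial_XJ_0)\,\partial_YX .
\end{equation}
If $Y\in\Nu$ and $X\perp Y$, this reduces to $|X|^2(\partial_YJ_0)x=0$. Hence $\partial_YJ_0=0$ for every $Y\in\Nu$. Now \eqref{eq:codazzi} shows that $W:=\partial_XX$ satisfies $(\partial_YJ_0)W=0$ for all tangent $Y$. Also $\ip{W,x}=-|X|^2\neq0$. So the substitution $z=x+tW$ is formally invertible, and
\[
T(x+tW):=f+tJ_0W
\]
defines $T\in\K[[h]]^N$. Differentiating in $t$ and along $Y$ gives $dT(x+tW)=J_0$. Thus $T$ is a formal isometry. As $J=dT$ does not depend on $t$, the kernel $\D$ is a direct summand of $\K[[h]]^m$, and at $h=0$ it equals $\Nu\oplus\K W$.

\emph{Step 3: Absence of poles.} Let $V$ be the localization of $R$ at a prime element, and let $\mathfrak m$ be its maximal ideal. This is a discrete valuation ring which is stable under the $\partial_i$. Since $R$ is the intersection of these rings, it suffices to prove that $J$ has entries in $V[[h]]$.

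Choose $X\in\Nu\cap V^m$ which is non-zero modulo $\mathfrak m$. Some $\ip{X,\partial_ix}$ is a unit, and $\alpha(X,\partial_ix)=\ip{X,\partial_ix}\xi$. Hence $\xi$ and $J_0$ have entries in $V$. Choosing a Pl\"ucker coordinate of $\D|_{h=0}$ of least valuation, we obtain a normal basis $W_a$ of $\D$ whose constant terms lie in $V^m$.

We will find equations of the form $u\,\partial_h\varphi=\Phi$, first for $\varphi=(W_a)_{a\in I}$ and then for $\varphi=J$. Here $u$ and $\Phi$ are polynomials over $V[[h]]$ in $\varphi$ and the $\partial_i\varphi$, and the constant term of $u$ is a unit of $V$. Such an equation shows, by induction on the power of $h$, that $\varphi$ has entries in $V[[h]]$.

If some $dh(W_a)$ is a unit at $h=0$, the equations \eqref{eq:geod} have the required form. So assume $dh(W_a)|_{h=0}\in\mathfrak m$ for all $a$, and put $b_{ia}:=dh(\partial_iW_a)$. For $X=\sum X_aW_a\in\Nu\cap V^m$, differentiation of $\ip{x,X}=0$ gives, at $h=0$,
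\[
\sum_aX_ab_{ia}\equiv2\ip{\partial_ix,X}\pmod{\mathfrak m}.
\]
The reduction of $\Nu\cap V^m$ modulo $\mathfrak m$ is a space of tangent vectors of dimension at least $2$. Hence the matrix $(b_{ia})$ has a $2\times2$ minor which is a unit at $h=0$.

Applying \eqref{eq:comm} to the vector $\partial_iz$ expresses
\[
b_{ia}\,\partial_hW_b-b_{ib}\,\partial_hW_a
\]
as a polynomial in the tangential derivatives of $W_a$ and $W_b$. Using the unit minor, we solve for two of the $\partial_hW_a$, and then for all the others. Thus every $W_a$ lies in $V[[h]]^m$. Finally, \eqref{eq:sym} with $Y=\partial_iz$ reads
\[
(\partial_{\partial_iW_a}J)\,U=(\partial_iJ)\,\partial_UW_a .
\]
The coefficient of $\partial_hJ$ here is $b_{ia}$, which is a unit at $h=0$ for some $i$ and $a$. This is the required equation for $J$.
\end{proof}

\subsection{Smooth dependence on the point}

To obtain estimates we apply Proposition~\ref{prop:exist} to a second kind of model. Take positive numbers $\eps_k\to0$, points $y_k$ in a compact subset of the chart, and a free ultrafilter on the indices. Let $\kk$ be the associated Robinson field, with absolute value $\|\cdot\|$, and let $R$ be the Tate algebra over $\kk$ in variables $\eta_1,\dots,\eta_n$ (see Appendix~\ref{app}). Square brackets denote the class of a sequence in $\kk$, and $\eps:=[\eps_k]$. Put
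\[
\iota\varphi:=\sum_\nu\frac{[\partial^\nu\varphi(y_k)]}{\nu!}\,\eps^{|\nu|/2}\eta^\nu,\qquad \partial_i:=\eps^{-1/2}\frac{\partial}{\partial\eta_i}.
\]
We call this a \emph{Tate model}. By Taylor's theorem, the value of $\iota\varphi$ at the class of a bounded sequence $\eta_k\in\R^n$ is $[\varphi(y_k+\eps_k^{1/2}\eta_k)]$.

\begin{proposition}[Smoothness along the sphere]\label{prop:whitney}
At each $x\in S$ there is a unique formal isometry $T_x$ extending the Taylor series of $f$. There is a smooth map $G:\R^m\to\R^N$ whose Taylor series at every $x\in S$ is $T_x$.
\end{proposition}
\begin{proof}
Choose an extension $T_x$ in each Taylor model, and let $F_j(x)$ be the value at $x$ of its coefficient of $h^j$. We prove by induction that $F_j$ is smooth and that, in every Taylor or Tate model, the coefficient of $h^j$ in every extension is $\iota F_j$. This holds for $F_0=f$. Assume it for all indices less than $j\geq1$.

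A limit plane of $T_x$ has dimension at least $3$. So there is a $2$-plane $\Pi_x$, tangent to $S$ at $x$, on which $T_x$ is affine. At the point $x+X$, with $X\in\Pi_x$, we have $h=-|X|^2$. Hence the part of degree $2j$ of $T_x(x+X)$ is
\begin{equation}\label{eq:2j}
F_j(x)(-|X|^2)^j+(\text{terms involving derivatives of }F_0,\dots,F_{j-1}\text{ at }x),
\end{equation}
and the parts of lower degree involve only $F_0,\dots,F_{j-1}$. Since \eqref{eq:2j} vanishes, $F_j$ is locally bounded.

Let $\sum\hat F_ih^i$ be an extension in a Tate model. Let $\eta$ be the class of a bounded sequence $\eta_k$, and let $x_k\in S$ have coordinates $y_k+\eps_k^{1/2}\eta_k$. We claim that
\begin{equation}\label{eq:agree}
\hat F_j(\eta)=[F_j(x_k)].
\end{equation}
Expand the extension at $\eta$. This gives a formal isometry over $\kk$ centred at $[x_k]$. Restrict it to the plane spanned by the classes of orthonormal bases of the $\Pi_{x_k}$. By the inductive hypothesis and \eqref{eq:2j}, the result is an affine map plus a series
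\[
U=c\,(-|X|^2)^j+(\text{terms of degree}>2j),\qquad c:=\hat F_j(\eta)-[F_j(x_k)].
\]
The restriction is isometric, so $\ip{U_{11},U_{22}}=|U_{12}|^2$. The lowest order term of this equation is $|c|^2\det D^2(|X|^{2j})=0$. The determinant is non-zero, hence $c=0$, proving \eqref{eq:agree}.

The Gauss norm of an element of $R$ is attained at some constant point $\eta\in\R^n$, since a non-zero polynomial over the residue field cannot vanish on $\R^n$. As $F_j$ is locally bounded, \eqref{eq:agree} shows that all coefficients of $\hat F_j$ have absolute value at most $1$.

Let $v_k\in\R^n$ have length $\eps_k$, and take the $D$-th finite difference of $F_j$ at $y_k$ with step $v_k$. By \eqref{eq:agree}, its class is the $D$-th difference of $\hat F_j$ at $0$ with a step of absolute value $\|\eps\|^{1/2}$. This operation annihilates monomials of degree less than $D$, so the class has absolute value at most $\|\eps\|^{D/2}$. The sequences were arbitrary. Therefore, for each $D\ge1$, the $D$-th differences of $F_j$ with step $v$ are $O(|v|^{D/2-1/4})$, locally uniformly. By Marchaud's theorem $F_j$ is smooth.

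Now $\iota F_j$ is defined, and by \eqref{eq:agree} it agrees with $\hat F_j$ at all $\eta\in\R^n$. Hence $\hat F_j=\iota F_j$. The Taylor model at $y_0$ embeds in the Tate model with $y_k=y_0$ by $y-y_0=\eps^{1/2}\eta$, so the same conclusion holds there. This completes the induction.

In particular $T_x$ is unique, and so does not depend on the chart. Borel's lemma applied to $\sum F_jh^j$, with a partition of unity, produces $G$.
\end{proof}

\section{Transport of jets to the interior}\label{sec:transport}

For $x\in S$ let $A_x(w):=f(x)+dG(x)(w-x)$. This is an affine isometry which depends smoothly on $x$. By \eqref{eq:gauss}, the plane $\Pi_x$ lies in the kernel of $D^2G(x)$. Hence the map $x\mapsto A_x$ has rank at most $n-2$ everywhere. A \emph{class} is a connected component of a fibre of this map.

\subsection{Covering the ball}

\begin{lemma}[Covering by classes]\label{lem:cover}
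Every $z\in B^\circ$ lies in $\conv K$ for some class $K$. On $\conv K$ we have $F=A_x$ for any $x\in K$. In particular $F$ is the only $1$-Lipschitz extension of $f$.
\end{lemma}
\begin{proof}
The second statement is Lemma~\ref{lem:hull} with $\eta=0$. Suppose the first fails for $z$. Then for each class $K$ there is a vector $a_K$ with $\ip{a_K,x-z}>0$ on $K$.

A component of a compact set is the intersection of its relatively open and closed neighbourhoods. So there are a neighbourhood $O$ of the value of $A$ on $K$, and an open and closed subset $U\supseteq K$ of $A^{-1}(O)$, such that $\ip{a_K,x-z}>0$ on $U$. Take a smooth function $\chi\ge0$ with compact support in $O$ which is positive at $A(K)$. Define $\chi_K$ to be $\chi\circ A$ on $U$ and zero elsewhere. It is smooth, and is locally a smooth function of $A$.

By compactness, a finite sum $\varphi=\sum\chi_Ka_K$ satisfies $\ip{\varphi(x),x-z}>0$ on all of $S$. Then $\varphi/|\varphi|:S\to S$ is homotopic to $(x-z)/|x-z|$, so it has degree one. But its rank is at most $n-2$ everywhere, a contradiction.
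\end{proof}

\begin{lemma}[Expansion at the boundary]\label{lem:bdryexp}
If $x\in S$ and $\ip{e,x}<0$, then $F(x+se)=G(x+se)+O(s^\infty)$ as $s\to0^+$.
\end{lemma}
\begin{proof}
Fix $M\ge2$ and let $r=r(T_x)$. The substitution $(s,u)\mapsto x+se+s^Mu$ is dominant. So there is $u\in\R^m$ such that $\Delta_r(T_x)$ does not vanish along $c(s):=x+se+s^Mu$. The kernel of the Hessian along $c$ has rank at least $3$, so it contains a formal vector $v(s)\perp c(s)$ with $v(0)\ne0$. Choose a representative which is exactly orthogonal to $c(s)$.

For small $s>0$, the point $c(s)$ is the midpoint of a chord with ends $c\pm\tau v\in S$, where $\tau=O(s^{1/2})$. By Lemma~\ref{lem:straight},
\[
f(c\pm\tau v)=G(c)\pm\tau\,dG(c)v+O(s^\infty).
\]
Also $dG(c)$ is within $O(s^\infty)$ of a linear isometry. Lemma~\ref{lem:hull} gives $F(c)=G(c)+O(s^\infty)$. Since $F$ and $G$ are Lipschitz on $B$, we get $F(x+se)-G(x+se)=O(s^M)$, and $M$ was arbitrary.
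\end{proof}

\subsection{Anchored jets}

\begin{definition}
An \emph{elementary jet} consists of a point $z\in B^\circ$, a regular formal isometry $T$ centred at $z$, and points $x_0,\dots,x_m\in S$ of its leaf, called \emph{anchors}, such that:
\begin{itemize}
\item $\conv\{x_i\}$ contains $z$ and contains no focal point;
\item the continuation of $T$ to $x_i$ is $T_{x_i}$ for each $i$.
\end{itemize}
An \emph{anchored jet} is a limit $(z,T,x_0,\dots,x_m)$ of elementary jets with $z\in B^\circ$, where the series converge coefficient by coefficient. We write $v_i:=x_i-z$.
\end{definition}

\begin{proposition}[Existence of elementary jets]\label{prop:elem}
Almost every $z\in B^\circ$ carries an elementary jet.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:sard} to the projection $(x,x',z)\mapsto z$ of $S\times S\times B^\circ$, and to the following countable family of functions:
\begin{itemize}
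\item the components of $A_x-A_{x'}$;
\item the components of $D^{l+1}G(x)(z-x,\dots,z-x,\cdot)$ for $l\ge1$, and the same for $x'$;
\item all minors of $D^2G(x)$ and of $D^2G(x')$.
\end{itemize}
Let $z$ lie outside the resulting null set, let $K$ be a class with $z\in\conv K$, and let $x,x'\in K$.

By Lemmas~\ref{lem:cover} and~\ref{lem:bdryexp}, $T_x$ is affine on the line through $x$ and $z$. By \eqref{eq:gauss}, $dT_x$ is constant on this line. The same holds for $x'$. So the functions of the first two kinds vanish at $(x,x',z)$. We obtain formal maps $x(u),x'(u)$ into $S$, through $x$ and $x'$, such that all functions of the family vanishing at $(x,x',z)$ vanish identically at $(x(u),x'(u),z+u)$.

Put $\Theta(u,t):=x(u)+t(z+u-x(u))$. The functions of the second kind give
\[
dT_x(\Theta(u,t))=dT_x(x(u)).
\]
The determinant of $\partial\Theta/\partial u$ at $u=0$ is a polynomial in $t$ which equals $1$ at $t=1$. So $\partial\Theta/\partial u$ is invertible over the fraction field. Let $\rho$ be the rank of $T_x$. The minors of order $\rho+1$ vanish along $x(u)$, so the right hand side has a differential of rank at most $\rho$. Hence $\Delta_{\rho+1}(T_x)\circ\Theta=0$. As $\Theta$ is dominant, $T_x$ is regular.

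Let $\Psi$ be the map in \eqref{eq:cont} for $T_x$, and write $x(u)=\Psi(p(u),q_0(u))$. The vector $z+u-x(u)$ lies in the kernel of the Hessian at $x(u)$, which is spanned by the $W_a(p(u))$. Hence $z+u=\Psi(p(u),q(u))$ for some $q(u)$. So $\Psi$ has a right inverse at $z$, which means that $z$ is not focal. By \eqref{eq:cont}, the continuation of $T_x$ to $z$ is $z+u\mapsto A_{x(u)}(z+u)$.

The same applies to $x'$, and $A_{x(u)}=A_{x'(u)}$. Thus all the $T_x$ with $x\in K$ are continuations of a single regular formal isometry $T$ at $z$. The connected set $K$ lies in the leaf of $T$ and avoids the focal points. These form a union of hyperplanes by Lemma~\ref{lem:rational}, so $\conv K$ avoids them too. Carath\'eodory's theorem provides the anchors.
\end{proof}

\begin{proposition}[Properties of anchored jets]\label{prop:anch}
There are constants $M_\nu$, depending only on $f$ and the multi-index $\nu$, such that the following hold.
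\begin{enumerate}
\item Every anchored jet satisfies $|\partial^\nu T(z)|\le M_\nu$. The anchored jets over a compact subset of $B^\circ$ form a compact set, and every point of $B^\circ$ carries one.
\item For each anchor $x_i$ and each $\nu$ there is a real analytic function $R_\nu$ on $[0,1]$ whose Taylor series is $\partial^\nu T(z+tv_i)$ at $t=0$ and $\partial^\nu T_{x_i}(z+tv_i)$ at $t=1$. For $|\nu|=1$ it is constant.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider an elementary jet and a point $w\in\conv\{x_i\}$. One anchor, say $x_0$, has weight at least $1/(m+1)$ in $w$. Normalize each affine factor of $\delta$ to equal $1$ at $x_0$. It is then positive at all anchors, and so is at least $1/(m+1)$ at $w$. By Lemma~\ref{lem:rational}, a component of the $\nu$-th derivative of the continuation to $x_0+t(w-x_0)$ has the form
\[
R(t)=\frac{P(t)}{\prod_j(1+c_jt)},\qquad 1+c_j\ge\frac1{m+1}.
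\]
The degree of $P$ and the number of factors are at most some $D=D(m,\nu)$. The Taylor coefficients of $R$ at $0$ up to order $D$ are bounded in terms of $G$, and $P$ is the truncation at degree $D$ of $R(t)\prod(1+c_jt)$. Hence
\[
|P(1)|\le C\prod(1+|c_j|)\le C(2m+1)^D\prod(1+c_j).
\]
So the derivatives of all continuations to points of $\conv\{x_i\}$ are bounded by constants $M_\nu$. With Proposition~\ref{prop:elem}, this proves the first statement.

For an elementary jet, the functions $R_\nu$ are rational of bounded degree, and by the estimate just proved all their derivatives are uniformly bounded on $[0,1]$. A sequence of them has a subsequence converging in $C^\infty[0,1]$. Normalizing the denominators shows that the limit is rational. Being smooth, it has no poles in $[0,1]$. So the second statement passes to anchored jets.
\end{proof}

\section{Smoothness of the extension}\label{sec:smooth}

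\subsection{Comparison with anchored jets}

In this subsection we give two ways of comparing $F$ with an anchored jet.

\begin{lemma}[Approximation along a line]\label{lem:approx}
Let $(z,T,x_i)$ be an anchored jet, $r=r(T)$, and let $\tilde T$ be a representative of $T$. Suppose that $\Delta_r(T)$ does not vanish identically on the line $z+se$, and that the limit plane along this line contains all the $v_i$. Then for all large $M$,
\[
F(c)=\tilde T(c)+O(s^\infty),\qquad c:=z+se+s^Mu,
\]
uniformly for $|u|\le2$. If $T$ is regular, the hypotheses hold for every $e$.
\end{lemma}
\begin{proof}
The last statement is clear, since then every limit plane is $\ker\gamma(z)$. Let $j$ be the order of the minor used to define the limit plane, and let $M>j$. All minors along $c$ agree modulo $s^M$ with those along $z+se$. So Cramer's rule gives a normal basis $W_a(s,u)$ of $\ker\gamma(c)$ with entries in $\R[u][[s]]$, whose value at $s=0$ is independent of $u$. Write $v_i=\sum v_{ia}W_a(0)$ and put $v_i(s,u):=\sum v_{ia}W_a(s,u)$.

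Fix $i$, abbreviate $v=v_i(s,u)$, and consider
\[
\sum_\nu\frac{R_\nu(t)}{\nu!}\,(c+tv-z-tv_i)^\nu .
\]
This is a power series in $s$ whose coefficients are polynomial in $u$ and analytic in $t\in[0,1]$. Its expansion at $t=0$ is $T(c+tv)$, which equals $T(c)+tJ(c)v$ by Lemma~\ref{lem:straight}. By analyticity this equality holds for all $t$. Expanding at $t=1$ gives
\begin{equation}\label{eq:transfer}
T_{x_i}(c+tv)=T(c)+tJ(c)v
\end{equation}
as formal series in $s$ and $t-1$.

Now truncate the $W_a$ at an arbitrary order $s^k$. The segment $[z,x_i]$ is transversal to $S$, so there is $t_i=1+O(s)$ with $x_i':=c+t_iv_i(s,u)\in S$. By \eqref{eq:transfer},
\[
f(x_i')=\tilde T(c)+d\tilde T(c)(x_i'-c)+O(s^k).
\]
A convex relation $\sum\lambda_iv_i=0$ implies $\sum\lambda_iv_i(s,u)=0$, so $c\in\conv\{x_i'\}$. As $d\tilde T(c)$ is within $O(s^\infty)$ of a linear isometry, Lemma~\ref{lem:hull} gives $F(c)=\tilde T(c)+O(|s|^{k/2})$.
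\end{proof}

\begin{lemma}[Null directions]\label{lem:null}
Let $(z,T,x_i)$ be an anchored jet and let $Y\in\ker\gamma(z)$ be a unit vector. Then
\[
F(z+\eps Y)+F(z-\eps Y)-2F(z)=O(|\eps|^3),
\]
uniformly for $z$ in a compact subset of $B^\circ$.
\end{lemma}
\begin{proof}
Let $A$ be the affine part of $T$ at $z$, and let $J$ be its linear part. By Proposition~\ref{prop:anch} we have $A=A_{x_i}$ for all $i$. Fix $i$, and let $\Gamma(t)$ be the analytic function on $[0,1]$ which continues $\gamma(Y,Y)$ along $z+tv_i$. Then
\[
(T-A)(z+yY+tv_i)=\tfrac12y^2\Gamma(t)+O(y^3),
\]
and \eqref{eq:gauss} gives $\ip{\Gamma,\Gamma''}=2|\Gamma'|^2$. If $\Gamma$ had a zero of finite order $a\ge1$, this would force $a(a-1)=2a^2$. Since $\Gamma(0)=0$, we conclude that $\Gamma\equiv0$.

Hence the Taylor series of $U(y,t):=(G-A)(z+yY+tv_i)$ at $(0,1)$ is divisible by $y^3$. This series satisfies the isometry equations
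\[
2\ip{U_y,JY}=-|U_y|^2,\qquad \ip{U_y,Jv_i}=-\ip{U_t,JY}-\ip{U_y,U_t}.
\]
The first shows that $\ip{U,JY}$ is divisible by $y^5$. The second then shows that $\ip{U,Jv_i}$ is divisible by $y^6$.

Put $w=z+\eps Y$ and choose $t_i=1+O(\eps)$ with $w+t_iv_i\in S$. By Taylor's theorem, with uniform constants,
\[
f(w+t_iv_i)=A(w)+t_iJv_i+U_i,\qquad U_i=O(|\eps|^3),\qquad\ip{U_i,Jv_i}=O(\eps^6).
\]
Let $H:=F(w)-A(w)$. Since $F$ is $1$-Lipschitz, $|H-U_i|^2\le2t_i\ip{H-U_i,Jv_i}$. Multiply by $\lambda_i/t_i$, where $\sum\lambda_iv_i=0$ is a convex relation, and sum. We get $\sum(\lambda_i/t_i)|H-U_i|^2=O(\eps^6)$. Hence $H=O(|\eps|^3)$, which implies the lemma.
\end{proof}

\subsection{Induction on the generic rank}

Let $\Omega$ be the set of points of $B^\circ$ near which $F$ is smooth. By Lemma~\ref{lem:approx}, an elementary jet over a point of $\Omega$ is the Taylor series of $F$. Taking limits, the same is true of every anchored jet over $\Omega$. In particular,
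\begin{equation}\label{eq:bound}
|\partial^\nu F|\le M_\nu\quad\text{on }\Omega .
\end{equation}
We will use the following criterion. Suppose that, for all directions $e$ in some open set, the restrictions of $F$ to lines of direction $e$ near $z$ are smooth, with derivatives of each order uniformly bounded. Then $z\in\Omega$. Indeed, the distributions $\partial_e^kF$ are bounded near $z$, and they span all derivatives of order $k$.

\begin{proposition}\label{prop:induct}
For every $\rho\ge0$, each anchored jet of generic rank at least $\rho$ lies over a point of $\Omega$.
\end{proposition}
\begin{proof}
The statement is vacuous for $\rho>m-3$. We assume it for $\rho+1$ and prove it for $\rho$.

\emph{Step 1: Anchored jets of rank at least $\rho$ lie over $\Omega$.} Such a jet $T$ at $z$ is either regular or, by the inductive hypothesis, lies over $\Omega$. In both cases $T$ is an asymptotic expansion of $F$ along every line through $z$.

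Let $T'$ be another anchored jet at $z$, and let $Y$ be in the kernel of its Hessian at $z$. Lemma~\ref{lem:null} gives $D^2T(z)(Y,Y)=0$, so $Y\in\ker D^2T(z)$ by \eqref{eq:gauss}. Hence all anchored jets at $z$ have rank at least $\rho$. By compactness, the same holds at all points near $z$.

Thus on every line near $z$, the map $F$ has an asymptotic expansion at every point, with coefficients bounded in terms of the $M_\nu$. By Oliver's theorem and the criterion above, $z\in\Omega$. If $\rho=0$ we are done, so assume $\rho\geq1$.

\emph{Step 2: Crossing a point on a line.} Suppose $z\in B^\circ$ and $z+se\in\Omega$ for all small $s<0$. By \eqref{eq:bound}, the Taylor series of $F$ at these points converge to a series $T$ as $s\to0^-$. Assume that $\Delta_\rho(T)(z+se)\not\equiv0$. We claim that $z+se\in\Omega$ for all small $s>0$, and that the Taylor series there also converge to $T$.

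We may assume $z\notin\Omega$. Take anchors at the points $z+se$ and pass to a convergent subsequence as $s\to0^-$. This makes $T$ an anchored jet, and $r(T)=\rho$ by the inductive hypothesis. Let $j$ be the order of the minor defining the limit plane along the line, and let $E$ be the span of the $\rho$ coordinate vectors corresponding to its columns.

For $s<0$, the vectors from $z+se$ to its anchors lie in $\ker D^2F(z+se)$. This Hessian has the asymptotic expansion $\gamma(z+se)$. By Cramer's rule, the limits $v_i$ of these vectors lie in the limit plane. So Lemma~\ref{lem:approx} applies. For a fixed large $M>2j$ we obtain $F=\tilde T+O(s^\infty)$ on the ball of radius $2s^M$ about $z+se$.

Suppose that, for arbitrarily small $s>0$, some point $w$ with $|w-z-se|\le s^M$ is not in $\Omega$. By Step 1 an anchored jet at $w$ has rank less than $\rho$, so the kernel of its Hessian contains a unit vector $Y\in E$. Lemma~\ref{lem:null} with $\eps=s^M$ gives
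\[
D^2\tilde T(w)(Y,Y)=O(s^M).
\]
Equation \eqref{eq:gauss} holds for $D^2\tilde T(w)$ up to $O(s^\infty)$, so $|D^2\tilde T(w)(Y,\cdot)|^2=O(s^M)$. But the chosen minor at $w$ is comparable to $s^j$, so this quantity is at least a positive multiple of $s^{2j}$. This is a contradiction.

Hence the ball of radius $s^M$ about $z+se$ lies in $\Omega$. On it, $F-\tilde T$ is $O(s^\infty)$ and has bounded derivatives of all orders. By interpolation, all its derivatives at the centre tend to zero. This proves the claim.

\emph{Step 3: Conclusion.} Let $T$ be an anchored jet at $z$ with $r(T)\ge\rho$. Choose a unit vector $e$ and an integer $j$ with $\partial_e^j\Delta_\rho(T)(z)\ne0$. There are $a,\kappa>0$ such that $|\partial_{e'}^j\Delta_\rho|\ge\kappa$ whenever $|e'-e|\le a$ and the derivatives of order at most $j+2$ entering this expression are within $a$ of those of $T$.

Call a segment \emph{good} if all but finitely many of its points lie in $\Omega$, and all derivatives of $F$ extend continuously along it. On a good segment these derivatives are smooth functions obeying \eqref{eq:bound}. By Step 1, each exceptional point is a zero of $\Delta_\rho$.

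There is $b>0$ with the following property:
\begin{quote}
($*$) If $w\in\Omega$ is within $b$ of $z$, the derivatives of $F$ at $w$ of order at most $j+2$ are within $a/2$ of those of $T$, and $|e'-e|\le a$, then the segment $w+se'$, $|s|\le b$, is good.
\end{quote}
Indeed, by \eqref{eq:bound} we can choose $b$ so that $|\partial_{e'}^j\Delta_\rho|\ge\kappa$ on any good subsegment containing $w$. By Rolle's theorem such a subsegment has at most $j$ exceptional points, and by Step 2 it can be prolonged past either end.

Let $(z_l,T_l)$ be elementary jets converging to $(z,T)$. For large $l$ we have $\Delta_\rho(T_l)\ne0$. Since $T_l$ is regular, Step 1 gives $z_l\in\Omega$, and ($*$) applies at $z_l$. Fix $b_1>0$ much smaller than $a$ and $b$. As $|\partial_e^j\Delta_\rho|\ge\kappa$ on the segment $z_l+se$, $0\le s\le b_1$, it contains a point $w_l$ at which $\Delta_\rho\ge\kappa'$, with $\kappa'>0$ independent of $l$.

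By \eqref{eq:bound}, $\Delta_\rho$ is uniformly Lipschitz on any ball contained in $\Omega$. Together with Step 1, this shows that a ball about $w_l$ of radius $b_2\le b_1$, independent of $l$, lies in $\Omega$. For $b_1$ small and $l$ large, ($*$) applies at all points of this ball. Fix such an $l$ with $|z_l-z|<b_2/2$. Every line passing sufficiently close to $z$, with direction sufficiently close to $e$, meets the ball and is therefore good near $z$. By the criterion above, $z\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Existence and uniqueness of $F$ follow from Proposition~\ref{prop:short}, Kirszbraun's theorem and Lemma~\ref{lem:cover}. Every point of $B^\circ$ carries an anchored jet, so $\Omega=B^\circ$ by Proposition~\ref{prop:induct} with $\rho=0$. The Taylor series of $F$ are formal isometries, hence $dF^tdF=I$. By \eqref{eq:bound}, all derivatives of $F$ are Lipschitz on $B^\circ$. So $F$ is smooth on $B$.
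\end{proof}

\section{Applications and Examples}

\begin{corollary}[Isometric homotopy]
Suppose $N\le2n-1$. Every smooth isometric immersion $f:S^n\to\R^N$ is joined to a standard embedding by a smooth family of isometric immersions.
\end{corollary}
\begin{proof}
For $t\in[0,1]$ let $f_t(x):=F(0)+\int_0^1dF(\tau tx)\,x\,d\tau$. This is smooth in $(t,x)$. For $t>0$ it equals $F(0)+(F(tx)-F(0))/t$, which is isometric. Also $f_1=f$, and $f_0$ is the restriction of an affine isometry.
\end{proof}

\begin{corollary}[A smooth umbilical normal field]
Suppose $N\le 2n-1$. Every smooth isometric immersion $f:S^n\to\R^N$ has a smooth unit normal field whose shape operator is the identity at every point.
\end{corollary}
\begin{proof}
Take $\xi(x):=-dF(x)x$. Then $\alpha=D^2F+\ip{\cdot,\cdot}\xi$ on $TS$, and $D^2F$ is orthogonal to $\xi$.
\end{proof}

In particular every point is a weak umbilic in the sense of \cite{Moo77}. This pointwise statement is attributed to \cite{Moo77} in \cite[Section~2]{Moo25}; we have not used it.

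\begin{example}[Some bound on $N$ is necessary]
Let $g$ be the round metric. Choose a smooth function $\varphi$ on $S^n$ with $|d\varphi|<1$ whose values at the two poles differ by more than $2$. This is possible because the poles are at distance $\pi$. By Nash's theorem, $g-d\varphi^2$ is induced by a smooth map $\psi$ into some Euclidean space. Then $(\varphi,\psi)$ is an isometric immersion of $S^n$ which lengthens a chord. It therefore has no isometric extension to the ball.
\end{example}

\section{Conclusion}

We have shown that for $N\le2n-1$, restriction to the boundary is a bijection from the smooth isometric immersions of the closed ball $B$ into $\R^N$ onto those of $S^n$. The bound on $N$ enters in two ways. It gives Otsuki's lemma, and hence the Lipschitz extension. It also gives two independent null directions tangent to the sphere, on which both arguments of Section~\ref{sec:bdry} depend.

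Our argument does not give effective estimates for the derivatives of $F$ in terms of those of $f$. It would be interesting to determine how many derivatives are lost when $f$ is only finitely differentiable.

\appendix
\section{Analytic tools}\label{app}

We have used the following standard results.

\begin{description}
\item[Kirszbraun's theorem \cite{Kir34}.] A $1$-Lipschitz map from a subset of $\R^m$ to $\R^N$ has a $1$-Lipschitz extension to $\R^m$.

\item[Oliver's theorem \cite{Oli54}.] Suppose a function on an interval has, at each point $t$, an expansion $\sum_{i\le k}a_i(t)s^i/i!+o(s^k)$ in the increment $s$. If $a_k$ is bounded, then the function is $k$ times differentiable and $a_k$ is its $k$-th derivative.

\item[Marchaud's theorem {\cite{Tri83}}.] Suppose the $D$-th differences of a continuous function with step $v$ are $O(|v|^\sigma)$ locally uniformly, where $0<\sigma<D$. Then the function is of class $C^k$ for all $k<\sigma$.

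\item[Robinson's field \cite{LR75}.] Fix positive numbers $\eps_k\to0$ and a free ultrafilter. For a real sequence $a=(a_k)$, let $\|a\|$ be the limit of $\exp(-\log|a_k|/\log\eps_k)$ along the ultrafilter. The sequences with $\|a\|<\infty$, modulo those with $\|a\|=0$, form an ordered field $\kk$. It is complete for the non-archimedean absolute value $\|\cdot\|$.

\item[Tate algebras {\cite[Chapter~5]{BGR84}}.] The power series over $\kk$ in $n$ variables whose coefficients tend to zero form a unique factorization domain. The Gauss norm of such a series is the largest absolute value of its coefficients.
\end{description}

We also used the following consequence of Sard's theorem.

\begin{lemma}\label{lem:sard}
Let $\pi:X\to\R^m$ be a smooth map of a manifold, and let $\mathcal G$ be a countable family of smooth functions on $X$. For almost every $z$ and every $p\in\pi^{-1}(z)$, there is a smooth local section $\sigma$ of $\pi$ with $\sigma(z)=p$ such that, for each $g\in\mathcal G$ with $g(p)=0$, the Taylor series of $g\circ\sigma$ at $z$ vanishes.
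\end{lemma}
\begin{proof}
Define a countable family of submanifolds recursively, starting from $X$. Given a member $M$, fix a countable atlas of it. For each chart and each partial derivative $\psi$, of order zero or more, of each $g|_M$, add the submanifold $\{\psi=0,\ d\psi\ne0\}$. By Sard's theorem, almost every $z$ is a regular value of $\pi|_M$ for all members $M$.

For such a $z$ and $p\in\pi^{-1}(z)$, choose a member $M\ni p$ of least dimension. If $g(p)=0$, then $g|_M$ vanishes to infinite order at $p$, since otherwise $p$ would lie in a member of smaller dimension. Any local section of $\pi|_M$ through $p$ has the required property.
\end{proof}

\begin{thebibliography}{Moo96}
\bibitem[BGR84]{BGR84} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean Analysis}, Springer, 1984.
\bibitem[DT92]{DT92} M.~Dajczer and R.~Tojeiro, On compositions of isometric immersions, \emph{J. Differential Geom.} 36 (1992).
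\bibitem[Har75]{Har75} D.~K.~Harrison, A Grothendieck ring of higher degree forms, \emph{J. Algebra} 35 (1975).
\bibitem[Hen76]{Hen76} W.~Henke, \"Uber die isometrische Fortsetzbarkeit isometrischer Immersionen der Standard-$m$-Sph\"are $S^m$ in $\R^{m+2}$, \emph{Math. Ann.} 219 (1976).
\bibitem[Hui98]{Hui98} G.~Huisken, A distance comparison principle for evolving curves, \emph{Asian J. Math.} 2 (1998).
\bibitem[Jor82]{Jor82} H.~Joris, Une $C^\infty$-application non-immersive qui poss\`ede la propri\'et\'e universelle des immersions, \emph{Arch. Math.} 39 (1982).
\bibitem[Kir34]{Kir34} M.~D.~Kirszbraun, \"Uber die zusammenziehende und Lipschitzsche Transformationen, \emph{Fund. Math.} 22 (1934).
\bibitem[LR75]{LR75} A.~H.~Lightstone and A.~Robinson, \emph{Nonarchimedean Fields and Asymptotic Expansions}, North-Holland, 1975.
\bibitem[Moo77]{Moo77} J.~D.~Moore, Submanifolds of constant positive curvature I, \emph{Duke Math. J.} 44 (1977).
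\bibitem[Moo96]{Moo96} J.~D.~Moore, On extendability of isometric immersions of spheres, \emph{Duke Math. J.} 85 (1996).
\bibitem[Moo25]{Moo25} J.~D.~Moore, Submanifolds of constant negative curvature: a generalization of Hilbert's theorem, arXiv:2512.00973.
\bibitem[Oli54]{Oli54} H.~W.~Oliver, The exact Peano derivative, \emph{Trans. Amer. Math. Soc.} 76 (1954).
\bibitem[One65]{One65} B.~O'Neill, Umbilics of constant curvature immersions, \emph{Duke Math. J.} 32 (1965).
\bibitem[Thi20]{Thi20} V.~Thilliez, Functions with ultradifferentiable powers, \emph{Results Math.} 75 (2020).
\bibitem[Tri83]{Tri83} H.~Triebel, \emph{Theory of Function Spaces}, Birkh\"auser, 1983.
\bibitem[Whi79]{Whi79} L.~Whitt, Isometric homotopy and codimension-two isometric immersions of the $n$-sphere into Euclidean space, \emph{J. Differential Geom.} 14 (1979).
\end{thebibliography}

\end{document}
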